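\documentclass[11pt,oneside]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\newcommand{\bone}{\beta_1^{(2)}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\wT}{\widetilde\Theta}
\newcommand{\norm}[1]{\lVert #1\rVert}
\renewcommand{\emph}[1]{\textbf{#1}}

\begin{document}

\title{Free subgroups of torsion-free groups\\ with positive first $\ell^2$--Betti number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every countable torsion-free group with positive first $\ell^2$--Betti number contains a nonabelian free subgroup. Peterson--Thom obtained this conclusion under a weak form of the Atiyah conjecture, and raised the problem of removing that assumption. By examples of Osin, the statement fails for groups with torsion. The main tool is an inequality for a shortest relation in a torsion-free group, with constants independent of the group and of the relation. In particular, every torsion-free Tarski monster has vanishing first $\ell^2$--Betti number.
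\end{abstract}

\section{Introduction}

Let $G$ be a countable group. Its \emph{first \boldmath$\ell^2$--Betti number} $\bone(G)$ is the von Neumann dimension of $H^1(G,\ell^2G)$ (see \cite{Lu,PT}). This number is zero for amenable groups \cite{CG}, and is $k-1$ for the free group of rank $k\ge1$. Positivity of $\bone(G)$ is thus a strong form of nonamenability.

Olshanskii \cite{Ol80} showed that a nonamenable group need not contain the free group $F_2$, and one may ask whether the stronger condition forces such a subgroup. For groups with torsion it does not. Osin \cite{Os} constructed finitely generated torsion groups with $\bone>0$, and L\"uck--Osin \cite{LO} found residually finite ones. In the other direction, Lackenby \cite{La} proved that finitely presented residually $p$--finite groups with $\bone>0$ are large.

For torsion-free groups, Peterson--Thom \cite[Theorem 4.1 and Corollary 4.4]{PT} proved that $\bone(G)>0$ implies $F_2\le G$, provided that
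\begin{equation}\tag{$\star$}
\text{every nonzero element of $\mathbb ZG$ acts injectively on $\ell^2G$.}
\end{equation}
They raised the problem of removing this assumption \cite[\S4.2]{PT}. Condition $(\star)$ follows from the strong Atiyah conjecture. It therefore holds for the torsion-free groups in Linnell's class \cite{Li}, for locally indicable groups by Jaikin-Zapirain--L\'opez-\'Alvarez \cite{JL}, and for torsion-free subgroups of hyperbolic groups by recent work of Bunina--Miasnikov--Muliarchyk \cite{BMM}. But it implies Kaplansky's zero divisor conjecture over $\mathbb Q$, whose analogue in positive characteristic has recently been disproved \cite{OA,Iv}.

We show that no such assumption is needed.

\begin{theorem}[Main theorem]\label{thm:main}
Every countable torsion-free group $G$ with $\bone(G)>0$ contains a nonabelian free subgroup.
\end{theorem}

A version with explicit free generators appears as Theorem~\ref{thm:precise}. Together with the description of $\bone$ by harmonic functions \cite{BV}, the theorem gives a vanishing result.

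\begin{corollary}
Let $G$ be a finitely generated torsion-free group with no nonabelian free subgroup. Then $\bone(G)=0$, and every harmonic function of finite energy on a Cayley graph of $G$ is constant.
\end{corollary}

For instance, the corollary applies to every torsion-free Tarski monster, that is, every nonabelian group whose proper nontrivial subgroups are all infinite cyclic \cite{Ol79}.

The proof starts, as in \cite{PT}, from a nonzero projection $p$ that annihilates all relations between two elements $a,b\in G$. Without $(\star)$ we know no lower bound for the trace of $p$, and a relation might have a kernel large enough to contain its range. In Section~\ref{sec:shortest} we show that the space spanned by a shortest relation, and the orthogonal complement of that space, obey approximate local formulas. These rely on the fact that a shortest relation in a torsion-free group is not a proper power. In Section~\ref{sec:construct} we construct two words in $a,b$ along which $p$ looks locally like a scalar. In Section~\ref{sec:free} we show that a relation between these words would contradict the local formulas.

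Under $(\star)$, Peterson--Thom obtain more than the existence of a free subgroup, and we do not recover their finer conclusions. In particular, our method leaves the following open.

\begin{problem}
Is every torsion-free $2$--generator group with $\bone>0$ free?
\end{problem}

\section{Preliminaries}

This section fixes notation and produces the projection $p$. Throughout, $G$ is countable and torsion-free, and $C$ denotes a positive \emph{absolute} constant whose value may change from one occurrence to the next.

\subsection{Equivariant operators and labelled graphs}

Our Hilbert spaces are $G$--isomorphic to closed invariant subspaces of $(\ell^2G)^m$, $m<\infty$, and our operators are bounded and commute with the left action of $G$. We write $\Tr$ for the von Neumann trace, which sums the diagonal entries over a set of orbit representatives. The dimension of an invariant subspace $\mathcal V$ is the trace of the projection $P_{\mathcal V}$ onto it. See \cite[Chapter 1]{Lu}. The quantity $\norm A_2^2=\Tr(A^*A)$ is the sum of the squared moduli of the matrix entries of $A$, one from each orbit. We use freely that
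\[
\norm{A^*}_2=\norm A_2,\qquad |\Tr(AA')|\le\norm A_2\norm{A'}_2,\qquad \norm{AA'}_2\le\norm A\,\norm{A'}_2,
\]
and that $\norm A_2^2\le\Tr A$ if $0\le A\le1$.

Edges of graphs are directed. An edge $e$ has origin $o(e)$, terminus $t(e)$ and reverse $\bar e$. We write $e\to f$ if $t(e)=o(f)$ and $f\ne\bar e$. A \emph{labelled graph} is a finite graph $\Theta$ without loops, with labels $[e]\in G$ such that $[\bar e]=[e]^{-1}$. The label $[\pi]$ of a path is the product of the labels of its edges. The \emph{cover} $\wT$ has vertices $(g,v)$, and edges $(g,e)$ from $(g,o(e))$ to $(g[e],t(e))$, for $g\in G$. Its \emph{girth} is the least length of a nontrivial cyclically reduced closed path in $\Theta$ with label $1$.

Distances between edges of $\wT$ are measured between midpoints. An operator whose blocks are indexed by pairs of edges has \emph{propagation} at most $m$ if all blocks between edges at distance greater than $m$ vanish.

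\subsection{The coset graph}\label{sub:coset}

Let $a,b\in G$ be nontrivial. The \emph{coset graph} $X$ of $\langle a,b\rangle$ has vertices $gv_a=g\langle a\rangle$ and $gv_b=g\langle b\rangle$ of two types, and an edge $g$ from $gv_a$ to $gv_b$, for each $g\in\langle a,b\rangle$. It is connected, and its $1$--chains lie in $\ell^2\langle a,b\rangle$. Let $p$ be the projection onto the orthogonal complement of the finite cycles. The next lemma uses the fixed point argument of \cite[\S4]{PT}.

\begin{lemma}\label{lem:p}
If $\bone(G)>0$, then $p\ne0$ for some choice of $a,b$.
\end{lemma}

\begin{proof}
By \cite[Theorem 2.2]{PT}, $\bone(G)$ is the dimension of the first cohomology of $G$ with coefficients in the ring of operators affiliated with its von Neumann algebra. So this ring admits a non-inner cocycle $c$. For $g\ne1$ the element $1-g$ is invertible in the ring, so $g$ has a unique fixed point $\xi_g$ for the affine action $g\cdot\xi=g\xi+c(g)$. As $c$ is not inner, $\xi_a\ne\xi_b$ for some $a,b$.

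The function $gv_a\mapsto g\cdot\xi_a$, $gv_b\mapsto g\cdot\xi_b$ changes by $g(\xi_b-\xi_a)$ along the edge $g$. Hence $z(\xi_b-\xi_a)=0$ for every cycle $z\in\mathbb Z\langle a,b\rangle$. It follows that some nonzero $y\in\ell^2G$ satisfies $z*y=0$ for all cycles $z$. After a right translation $y(1)\ne0$, and then the function $g\mapsto y(g^{-1})$ on $\langle a,b\rangle$ is nonzero and orthogonal to all cycles.
\end{proof}

From now on we assume that $G=\langle a,b\rangle$ and $p\ne0$, and we put
\[
\beta=\Tr p=p(1,1)=\sum_{g}|p(1,g)|^2\in(0,1].
\]
For vertices $v,v'$ of $X$, let $\Delta(v,v')\in\ell^2G$ be the image under $p$ of any path from $v$ to $v'$. Write $v\sim v'$ if $\Delta(v,v')=0$. This is an invariant equivalence relation, and $v_a\not\sim v_b$. An element permuting the classes of $v_a$ and $v_b$ preserves the nonzero vector $\Delta(v_a,v_b)$ up to sign. Such an element has finite order, so it is trivial.

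A sequence in $G$ \emph{diverges} if it eventually leaves every finite set.

\begin{lemma}\label{lem:diverge}
Let $v_1,\dots,v_m$ be vertices of $X$ with $m\ge1$ and $v_i\not\sim v_{i+1}$. Let $\tau_i=\tau_i(n)$ be divergent sequences with $\tau_iv_i\sim v_i$. Then $\tau_1\dotsm\tau_m$ diverges.
\end{lemma}

\begin{proof}
We use induction on $m$. Suppose that $m\ge2$ and that the product equals a fixed $g$ along a subsequence. Then
\[
\tau_1^{-1}\Delta(v_1,gv_m)=\Delta(v_1,v_2)+\sum_{i=2}^{m-1}\tau_2\dotsm\tau_i\,\Delta(v_i,v_{i+1}).
\]
Every term other than $\Delta(v_1,v_2)$ tends weakly to zero. So $v_1\sim v_2$, a contradiction.
\end{proof}

\section{Shortest cycles}\label{sec:shortest}

In this section we prove the local formulas, which are stated in Proposition~\ref{prop:local}. The projection $p$ plays no role here.

Let $\Theta$ be a labelled graph whose cover has girth $L$, with $1000\le L<\infty$. Let $w$ be a cyclically reduced closed path of length $L$ with label $1$. Since $G$ is torsion-free, $w$ is not a proper power. Fix weights $\mu_e=\mu_{\bar e}\ge0$. Edges of positive weight are \emph{marked}, and we assume that $w$ crosses at least one of them. Sums over marked edges use one fixed orientation of each. Finally, fix
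\[
0<\kappa\le1/100,\qquad \lambda=\exp(\kappa/L).
\]

\subsection{Strands}

Regard $w$ as an immersion of a circle with $L$ edges into $\Theta$. The edges of the circle over $\{e,\bar e\}$ are the \emph{strands} over $e$. Let $V_e=V_{\bar e}$ be the space of complex functions on them, and let $V_v$ be the space of functions on the vertices of the circle over $v$. For $o(e)=v$ there is a surjective coordinate projection $\rho_e\colon V_v\to V_e$. These data form a sheaf on $\Theta$ in the sense of Friedman \cite{Fr}. Put $\partial_ex=\sum_i\pm x_i$, where the sign is positive if $w$ runs along the strand $i$ in the direction of $e$. For the standard inner products,
\begin{equation}\label{eq:sheaf}
2\sum_v\dim V_v=\sum_e\dim V_e=2L,\qquad
\sum_{o(e)=v}\rho_e^*\rho_e=2,\qquad
\sum_{o(e)=v}\partial_e\rho_e=0.
\end{equation}

Following the circle for $L$ steps from a strand $i$, in the direction of $e$, gives a path $\pi_i=(e,e_1,\dots,e_L=e)$. Distinct strands over $e$ give distinct paths. Otherwise a nontrivial symmetry of the circle would preserve the immersion. A rotation would make $w$ a proper power, and a reflection would make it backtrack.

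\begin{lemma}\label{lem:irreducible}
Let $W_v\subseteq V_v$ and $W_e=W_{\bar e}\subseteq V_e$ be subspaces with $\rho_eW_{o(e)}\subseteq W_e$. If $2\sum_v\dim W_v\ge\sum_e\dim W_e$, then the subspaces are all zero or all full.
\end{lemma}

\begin{proof}
The orthogonal projections onto the subspaces satisfy $\rho_eP_{o(e)}\rho_e^*\le P_e$. Summing traces and using \eqref{eq:sheaf}, we see that equality holds for every $e$. Since this compression of $P_{o(e)}$ is a projection, $P_{o(e)}$ commutes with $\rho_e^*\rho_e$.

Suppose that the $(i,j)$ entry of $P_e$ is nonzero. Then so is the corresponding entry of $P_{t(e)}$. The two strands therefore leave $t(e)$ along the same edge $f$, and the corresponding entry of $P_f$ is nonzero. Continuing, we get $\pi_i=\pi_j$, so $i=j$. Thus all the projections are diagonal, and their diagonal entries are constant along the circle.
\end{proof}

\subsection{Hermitian forms on strands}

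We next replace the standard inner products by the solution of a Riccati equation. The result resembles the matrix systems with inner product of Kuhn--Steger \cite{KS}. For $\varepsilon\ge0$ put $q_e(x)=\mu_e|\partial_ex|^2+\varepsilon|x|^2$, and consider nonnegative Hermitian forms $Q_e$ on $V_e$, one for each directed edge, with
\begin{equation}\label{eq:riccati}
Q_e(x)=q_e(x)+\lambda^{-1}\min\Bigl\{\sum_{e\to f}Q_f(\rho_fz): z\in V_{t(e)},\ \rho_{\bar e}z=x\Bigr\}.
\end{equation}
The \emph{share} $\sigma_e$ of a marked edge is the least nonnegative number such that $\mu_e|\partial_ex|^2\le\sigma_e(Q_e+Q_{\bar e})(x)$ for all $x$. Let $\sigma$ be the sum of the shares.

\begin{lemma}\label{lem:forms}
For some $\varepsilon>0$, equation \eqref{eq:riccati} has a solution with $\sigma\le2\kappa$ and
\begin{equation}\label{eq:eps}
2\varepsilon|x|^2\le L^{-2}(Q_e+Q_{\bar e})(x)\qquad\text{for all $e$ and all $x\in V_e$.}
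\end{equation}
\end{lemma}

\begin{proof}
The right side of \eqref{eq:riccati} is monotone in the forms $Q_f$, so iterating it from zero gives an increasing sequence. Testing with the extension of $x$ by zero bounds the iterates by $(L\max\mu_e+\varepsilon)(1-\lambda^{-1})^{-1}|x|^2$. For $\varepsilon>0$ the limit is a positive definite solution $Q^\varepsilon$. As $\varepsilon\downarrow0$ these solutions decrease to forms $Q^0$. Infima commute with decreasing limits, so $Q^0$ solves \eqref{eq:riccati} with $\varepsilon=0$.

For any of these solutions put
\[
Q'_e=Q_e-q_e,\qquad H_e=q_e+Q'_e+Q'_{\bar e},\qquad H_v=\sum_{o(e)=v}Q_e\circ\rho_e.
\]
The null spaces $W_e$ of $H_e$ and $W_v$ of $H_v$ satisfy $\rho_eW_{o(e)}\subseteq W_e$. Pass to the quotients by these spaces, and identify forms with matrices. For $o(e)=v$, the minimum of $H_v$ on $\rho_e^{-1}(x)$ is $(Q_e+\lambda Q'_{\bar e})(x)$. This says that $\rho_eH_v^{-1}\rho_e^*=(Q_e+\lambda Q'_{\bar e})^{-1}$, whence
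\[
\dim V_v/W_v=\tr(H_vH_v^{-1})=\sum_{o(e)=v}\tr\bigl(Q_e(Q_e+\lambda Q'_{\bar e})^{-1}\bigr).
\]
Now $H_e\le Q_e+\lambda Q'_{\bar e}\le\lambda H_e$ and $Q_e+Q_{\bar e}=H_e+q_e$. Summing over $v$ gives
\begin{equation}\label{eq:count}
\lambda^{-1}(d_1+s)\le d_0\le d_1+s,
\end{equation}
where
\[
d_0=\sum_v\dim V_v/W_v,\qquad d_1=\tfrac12\sum_e\dim V_e/W_e,\qquad s=\tfrac12\sum_e\tr(q_eH_e^{-1}).
\]

For $\varepsilon>0$ we have $d_0=d_1=L$, so $\sigma\le s\le(\lambda-1)L\le2\kappa$. For $\varepsilon=0$, the number $\tr(q_eH_e^{-1})$ is the best constant in an inequality $\mu_e|\partial_ex|^2\le cH_e(x)$. Such inequalities pass to the limit, so again $s\le2\kappa<1$. As $d_0$ and $d_1$ are integers, \eqref{eq:count} gives $d_0\le d_1$. Lemma~\ref{lem:irreducible} now applies to the null spaces for $Q^0$. They are not all full, because $w$ crosses a marked edge, so they are zero. Hence each $Q^0_e+Q^0_{\bar e}$ is positive definite, and $Q^\varepsilon\ge Q^0$ satisfies \eqref{eq:eps} for small $\varepsilon$.
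\end{proof}

Fix such a solution. The minimizer $z$ in \eqref{eq:riccati} is unique and depends linearly on $x$. Put $M_{fe}x=\rho_fz$ for $e\to f$, and write $M_\pi$ for the composite of these maps along a reduced path $\pi$. The minimizer is orthogonal to $\ker\rho_{\bar e}$ for the form being minimized. So for every $z'\in V_{t(e)}$,
\begin{equation}\label{eq:orth}
Q_e(x,\rho_{\bar e}z')=q_e(x,\rho_{\bar e}z')+\lambda^{-1}\sum_{e\to f}Q_f(M_{fe}x,\rho_fz').
\end{equation}
By \eqref{eq:riccati} and \eqref{eq:sheaf} we also have
\begin{equation}\label{eq:conserve}
Q_e(x)=q_e(x)+\lambda^{-1}\sum_{e\to f}Q_f(M_{fe}x),\qquad
\partial_ex=\sum_{e\to f}\partial_fM_{fe}x.
\end{equation}

\begin{lemma}\label{lem:stray}
Let $\pi=(e,e_1,\dots,e_k)$ be a reduced path with $k\ge L$ that does not begin with any of the paths $\pi_i$. Then $Q_{e_k}(M_\pi x)\le\kappa\lambda^k(\dim V_e)\,Q_e(x)$.
\end{lemma}

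\begin{proof}
None of the paths $\pi,\pi_i$ begins with another. Iterate \eqref{eq:conserve} and sum over a $Q_e$--orthonormal basis. This gives
\[
\lambda^{-k}\norm{M_\pi}_{\rm HS}^2+\lambda^{-L}\sum_i\norm{M_{\pi_i}}_{\rm HS}^2\le\dim V_e,
\]
with Hilbert--Schmidt norms taken for the forms $Q$. The endomorphism $M_{\pi_i}$ of $V_e$ preserves the $i$th coordinate. So it has eigenvalue $1$, and its norm is at least $1$. Finally, $1-\lambda^{-L}\le\kappa$.
\end{proof}

\subsection{A mean value inequality}

Lift all these data to $\wT$. The lifts of $w$ are closed, and we call them \emph{cells}. They form one free $G$--orbit, and the strands over an edge of $\wT$ are edges of cells. Define
\[
\cH=\bigoplus_e(V_e,Q_e),\qquad \cU=\bigoplus_e(\mathbb C\oplus V_e),\qquad \cK=\ell^2(\text{marked edges of }\wT).
\]
The sums run over the directed edges of $\wT$, and $\cU$ has the standard inner product. Note that $\dim\cH=2L$. We extend $y\in\cK$ to all edges by $y(\bar e)=-y(e)$ and by zero on unmarked edges, and put $\hat y=(y(e),0)_e\in\cU$. Define $S\colon\cH\to\cH$ and $O\colon\cH\to\cU$ by
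\[
(S\xi)_f=\lambda^{-1/2}\sum_{e\to f}M_{fe}\xi_e,\qquad
(O\xi)_e=(\sqrt{\mu_e}\,\partial_e\xi_e,\ \sqrt\varepsilon\,\xi_e).
\]
There are two natural families of vectors in $\cH$.

First, an $\ell^2$ function $x$ on the cells gives a vector $\underline x\in\cH$, whose value on each strand is the value of $x$ on its cell. Define $\partial x\in\cK$ by $(\partial x)(e)=\sqrt{\mu_e}\,\partial_e\underline x_e$, and let $\cZ\subseteq\cK$ be the closure of the range of $\partial$. Equation \eqref{eq:orth} says that
\[
\underline x=\lambda^{-1/2}S^*\underline x+O^*O\underline x.
\]

Second, let $y\in\cZ^\perp$. Then $\sqrt{\mu_e}\,y(e)$ sums to zero around each cell. So $y$ has a \emph{potential}: an $\ell^2$ function $\phi$ on the vertices of the disjoint union of the cells, with increment $\sqrt{\mu_e}\,y(e)$ along every strand over $e$. Define $\psi\in\cH$ by
\[
Q_e(\xi,\psi_e)=\sum_i\pm\xi_i\,\overline{\phi(\text{endpoint of $i$ over }o(e))},
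\]
with the signs of $\partial_e$. Then
\begin{equation}\label{eq:psi}
Q_e(\xi,\psi_e)+Q_{\bar e}(\xi,\psi_{\bar e})=-\sqrt{\mu_e}\,\partial_e\xi\cdot\overline{y(e)},
\end{equation}
while $\sum_{o(f)=v}Q_f(\rho_fz,\psi_f)=0$ for all $z\in V_v$. Applying the last identity to the minimizers in \eqref{eq:riccati} gives
\[
\psi=\lambda^{1/2}S^*\psi-O^*\hat y.
\]
Also $\langle\underline x,\psi\rangle=-\langle\partial x,y\rangle=0$ by \eqref{eq:psi}.

Consider the closed invariant subspaces
\[
\cX=\{(L^{-1/2}\underline x,\ O\underline x)\},\qquad \cY=\{(L^{-1/2}\psi,\ -\hat y)\}
\]
of $\cH\oplus\cU$, where $x$ and $(y,\phi)$ range over all choices. Iterating the two recursions, every $(h,u)$ in $\cX$ or $\cY$ satisfies
\begin{equation}\label{eq:iterate}
h=r^kS^{*k}h+L^{-1/2}\sum_{j=0}^{k-1}r^jS^{*j}O^*u\qquad(k\ge1),
\end{equation}
with $r=\lambda^{-1/2}$ on $\cX$ and $r=\lambda^{1/2}$ on $\cY$.

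Let $h_\cX,u_\cX$ and $h_\cY,u_\cY$ be the coordinate maps of these spaces, and put
\[
E_\cX=h_\cX h_\cX^*,\qquad E_\cY=h_\cY h_\cY^*,\qquad E=E_\cX+E_\cY.
\]
The operators $E_\cX$ and $E_\cY$ are positive contractions with orthogonal ranges. Write $\cY=\cY_0\oplus\cY_1$ orthogonally, where $\cY_0$ is given by $y=0$, and let $h_1$ be the restriction of $h_\cY$ to $\cY_1$. Both $\cX$ and $\cY_0$ have dimension $1$. Hence
\[
\Tr E_\cX=1-d,\quad \Tr E_\cY=1+d',\qquad\text{where }d=\norm{u_\cX}_2^2,\quad d'=\norm{h_1}_2^2.
\]
We compare $E$ with the averaging operator
\[
T=\frac1L\sum_{k=1}^K(S^k+S^{*k}),\qquad K=\Bigl\lfloor\frac{L-1}2\Bigr\rfloor.
\]

\begin{proposition}\label{prop:mean}
We have $\norm T_2^2\le2$ and
\[
\norm{T-E}_2^2+\frac{d'}2+\frac{\kappa^2}{25}\le6d+\frac8L.
\]
\end{proposition}

\begin{proof}
Since $2K<L$, distinct reduced paths of at most $K$ steps from a given edge of $\wT$ end in distinct directed edges. So if $\xi$ is supported on one directed edge, then $\xi,S\xi,\dots,S^K\xi$ have disjoint supports. Together with \eqref{eq:conserve}, the same fact gives
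\[
\norm{S^k}_2^2=2L-\sum_{j<k}\norm{OS^j}_2^2\qquad(k\le K).
\]
Moreover $\Tr S^k=0$ for $0<k<L$. Therefore
\begin{equation}\label{eq:T}
\norm T_2^2=\frac2{L^2}\sum_{k=1}^K\norm{S^k}_2^2\le2-\nu,\qquad
\nu=\frac2{L^2}\sum_{j<K}(K-j)\norm{OS^j}_2^2.
\end{equation}

Put $\nu_\cX=\Tr(E_\cX-E_\cX^2)=\norm{u_\cX h_\cX^*}_2^2$, and define $\nu_\cY$ in the same way. Then $\nu_\cX\le d$, and $\nu_\cY\le d'$ because $u_\cY$ vanishes on $\cY_0$. We have
\begin{equation}\label{eq:E}
\norm E_2^2=2-d+d'-\nu_\cX-\nu_\cY.
\end{equation}
Let $\alpha_\pm=(2/L)\sum_{k=1}^K\lambda^{\pm k/2}$. Solving \eqref{eq:iterate} for $S^{*k}h$ and summing over $k$ yields
\[
\Tr(TE_\cX)=\alpha_+(1-d)-2\operatorname{Re}\Tr(Fu_\cX h_\cX^*),\qquad
F=L^{-3/2}\!\!\sum_{0\le j<k\le K}\!\!r^{j-k}S^{*j}O^*.
\]
The corresponding formula for $\cY$ has main term $\alpha_-(1+d')$. For either value of $r$, disjointness of supports gives
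\[
\norm F_2^2\le\frac{\lambda^K}{L^3}\sum_{j<K}(K-j)^2\norm{OS^j}_2^2\le\frac{\lambda^K\nu}4.
\]
Consequently
\begin{align*}
2\alpha_+(1-d)+2\alpha_-(1+d')-2\Tr(TE)
&\le2\sqrt{\lambda^K\nu}\,(\sqrt{\nu_\cX}+\sqrt{\nu_\cY})\\
&\le\nu+\lambda^K(5\nu_\cX+\tfrac54\nu_\cY).
\end{align*}
Combining this with \eqref{eq:T} and \eqref{eq:E}, we get
\[
\norm{T-E}_2^2\le4-2(\alpha_++\alpha_-)+(2\alpha_++5\lambda^K-2)\,d-(2\alpha_--\tfrac54\lambda^K)\,d'.
\]
Our bounds on $\kappa$ and $L$ give $\alpha_+\le\lambda^K\le1.01$ and $\alpha_-\ge0.99$. So the coefficient of $d$ is at most $6$, and that of $-d'$ is at least $1/2$. Finally, $\lambda^{k/2}+\lambda^{-k/2}\ge2+(k\kappa/2L)^2$ implies
\[
\alpha_++\alpha_-\ge\frac{4K}L+\frac{\kappa^2K^3}{6L^3}\ge2-\frac4L+\frac{\kappa^2}{50}.\qedhere
\]
\end{proof}

\subsection{Local formulas}

\begin{proposition}\label{prop:local}
Put $\theta=d+1/L$. Then $\kappa^2\le C\theta$, and the following hold.
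\begin{enumerate}
\item[\textup{(a)}] There is an operator $T'$ on $\cH\oplus\cU$ of propagation at most $L/2$, with $\norm{T'}_2\le2$ and $\norm{P_\cX-T'}_2^2\le C\theta$.
\item[\textup{(b)}] There is an operator $R\colon\cH\oplus\cU\to\cK$ of propagation at most $L/30$, whose row at a marked edge $e$ has squared norm at most $C\sigma_e$. Its restriction $D$ to $\cX$ is a contraction with range in $\cZ$, and $\theta\le2\norm D_2^2+2/L$.
\item[\textup{(c)}] There is an operator $\Lambda$ on $\cK$ of propagation at most $L/30$, with diagonal entries $\sigma_e$ and $\norm\Lambda_2^2\le C\sigma$, such that for every operator $A$ on $\cK$,
\[
|\Tr(\Lambda P_{\cZ^\perp}A)|\le C\sqrt{\sigma\theta}\,\norm A.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:mean}, each of $\kappa^2$, $d'$ and $\norm{T-E}_2^2$ is at most $C\theta$.

(a) Let $P_+$ be the projection of $\cH$ onto the vectors with $\xi_e=\xi_{\bar e}$ for all $e$. It has propagation zero. It fixes every $\underline x$, and by \eqref{eq:psi} it kills $h_\cY(\cY_0)$. So $P_+E=E_\cX+P_+h_1h_1^*$, and $\norm{h_1h_1^*}_2^2\le d'$. The other three blocks of $P_\cX$ contain a factor $u_\cX$ or $u_\cX^*$, so $\norm{P_\cX-E_\cX\oplus0}_2^2\le3d$. Take $T'=P_+T\oplus0$.

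(b) For a marked edge $e$, define $\zeta_e\in V_e$ by $(Q_e+Q_{\bar e})(\xi,\zeta_e)=\sqrt{\mu_e}\,\partial_e\xi$. Then $\sqrt{\mu_e}\,\partial_e\zeta_e=(Q_e+Q_{\bar e})(\zeta_e)=\sigma_e$. Let $\Pi\colon\cK\to\cH$ send the basis vector $1_e$ to the vector equal to $\zeta_e$ on both $e$ and $\bar e$. Let $\Sigma$ be the diagonal operator on $\cK$ with entries $\sigma_e$. By the definitions and \eqref{eq:psi},
\[
\Pi^*\underline x=\partial x,\qquad \Pi^*\psi=-\Sigma y,\qquad \Pi^*O^*\hat y=2\Sigma y.
\]
With $m=\lfloor L/30\rfloor$, set
\[
R_r(h,u)=\frac{\sqrt L}m\sum_{k=1}^mr^k\,\Pi^*S^{*k}h+\sum_{j=0}^{m-1}\Bigl(1-\frac jm\Bigr)r^j\,\Pi^*S^{*j}O^*u.
\]
Averaging \eqref{eq:iterate} over $1\le k\le m$ shows that $R_r(h,u)=\sqrt L\,\Pi^*h$ on $\cX$ and on $\cY$, for the respective values of $r$. The ball of radius $m+1$ about $e$ is a tree. Hence the vectors $S^k\Pi1_e$, $0\le k\le m$, have disjoint supports, and \eqref{eq:conserve} gives
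\[
\norm{S^k\Pi1_e}^2\le\sigma_e,\qquad\sum_{j<m}\norm{OS^j\Pi1_e}^2\le\sigma_e.
\]
Therefore $\norm{R_r^*1_e}^2\le C\sigma_e$.

Take $R=R_r$ with $r=\lambda^{-1/2}$. On the vector $(h,u)\in\cX$ defined by $x$, the operator $D$ takes the value $\partial x$. By \eqref{eq:eps},
\[
2\norm{\partial x}^2\le\norm u^2\le2\norm{\partial x}^2+L^{-1}\norm h^2.
\]
So $D$ is a contraction and $d\le2\norm D_2^2+1/L$.

(c) Now let $r=\lambda^{1/2}$, and put $R'h=R_r(h,0)$ and $\Lambda y=R_r(0,\hat y)-\Sigma y$. Only the term $j=0$ of $R_r$ contributes to the diagonal of $\Lambda$, which is therefore $2\Sigma-\Sigma$. Both $\norm\Lambda_2^2$ and $\norm{R'}_2^2$ are at most $C\sigma$. For $(h,-\hat y)\in\cY$ we have $R_r(h,-\hat y)=-\Sigma y$, that is, $\Lambda y=R'h$.

The map $y_1\colon(h,-\hat y)\mapsto\sqrt2\,y$ is a bijection from $\cY_1$ onto $\cZ^\perp$, and $h_1^*h_1+y_1^*y_1=1$. So $P_{\cZ^\perp}-y_1y_1^*$ is a positive contraction of trace $d'$, and
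\[
\Lambda P_{\cZ^\perp}=\Lambda\,(P_{\cZ^\perp}-y_1y_1^*)+\sqrt2\,R'\,(h_1y_1^*).
\]
In each summand the first factor has $2$--norm at most $C\sqrt\sigma$, and the second has $2$--norm at most $\sqrt{d'}$. This proves the trace estimate.
\end{proof}

\section{Constructions of labelled graphs}\label{sec:construct}

We now construct graphs to which Section~\ref{sec:shortest} will be applied. We begin in \S\ref{sub:roses} with a rose whose petals carry the proposed free generators. A short path in its cover might join two edges between which $p$ has a large entry. In \S\ref{sub:arcs} we attach at most two arcs so as to control such paths on the scale of the girth. The resulting estimates are proved in \S\ref{sub:weights}.

Fix $0<\eta<1$. For a finite symmetric set $B\subseteq G$ containing $1$, let $p_B$ be obtained from $p$ by keeping only the entries $p(g,g')$ with $g^{-1}g'\in B$. Choose $B$ so that $\norm{p-p_B}_2\le\eta$, and let $m_B$ be the largest distance in $X$ from $v_a$ to $gv_a$, for $g\in B$. Next fix an even integer $N\ge6$ with
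\begin{equation}\label{eq:N}
(m_B+1)N^{-1/4}\le\eta.
\end{equation}
The last parameter is an integer $n$. All statements below hold when $n$ is sufficiently large in terms of these choices.

\subsection{Roses and jumps}\label{sub:roses}

Let $\Theta_0$ be a wedge of two circles, the \emph{petals}, each with $N$ edges. Color its vertices alternately $a$ and $b$, giving the wedge point color $a$. Number the edges $1,\dots,2N$ consecutively along the petals, starting from the wedge point, and orient each from color $a$ to color $b$. Label the edge $j$ by $a_jb_j$, where
\[
a_j=a^{2^jn},\qquad b_j=b^{2^jn}.
\]
The labels of the petals are
\begin{equation}\label{eq:gamma}
\gamma_1=\prod_{k=1}^{N/2}a_{2k-1}b_{2k-1}b_{2k}^{-1}a_{2k}^{-1},\qquad
\gamma_2=\prod_{k=N/2+1}^{N}a_{2k-1}b_{2k-1}b_{2k}^{-1}a_{2k}^{-1}.
\end{equation}

There is an equivariant graph map $\wT_0\to X$, sending $(g,v)$ to $gv_a$ or $gv_b$ according to the color of $v$. It sends the edge $(g,j)$ to the edge $ga_j$, which we call its \emph{position}. In passing from a lift of $i$ to an adjacent lift of $j\ne i$, the position is multiplied on the right by a \emph{turn}. The turn is $a_i^{-1}a_j$ at a vertex of color $a$, and $b_ib_j^{-1}$ at a vertex of color $b$. Every turn diverges with $n$ and fixes $v_a$ or $v_b$, and the colors alternate along a reduced path. Note that $2^j-2^i$ determines the ordered pair $(i,j)$.

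A \emph{jump} is a triple $J=(i,g,j)$, with $i,j\in\{1,\dots,2N\}$ and $g\in B$, that is not of the form $(i,1,i)$. A \emph{lift} of $J$ is a pair of lifts of $i$ and $j$ whose positions have the form $g_0,g_0g$. We view $J$ as an extra edge from $o(i)$ to $o(j)$, with label $a_iga_j^{-1}$ and reverse $(j,g^{-1},i)$.

A \emph{relation} is a closed path with label $1$ of one of the forms
\[
\pi,\qquad J\pi,\qquad J\pi J'\pi',
\]
where $J,J'$ are jumps, $\pi,\pi'$ are reduced paths in $\Theta_0$, and $\pi$ is nontrivial in the first case. It is \emph{degenerate} if it has two jumps and $|\pi|,|\pi'|\le2$. For $k=0,1,2$, let $l_k\le\infty$ be the least total length of the paths in $\Theta_0$ in a nondegenerate relation with $k$ jumps.

\begin{lemma}\label{lem:relations}
Each $l_k$ tends to infinity with $n$.
\end{lemma}

\begin{proof}
Otherwise one fixed closed path is a nondegenerate relation for infinitely many $n$. If it has no jump, its label is conjugate to a nonempty alternating product of turns, contrary to Lemma~\ref{lem:diverge}.

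If $\pi$ runs from $o(j)$ to $o(i')$, then $a_j^{-1}[\pi]a_{i'}$ is the product of the turns along a reduced path from the midpoint of $j$ to that of $i'$. There are at least $|\pi|-1$ of these turns. In a relation $J\pi$ this product is independent of $n$, so it is empty. That forces $J=(i,1,i)$, which is excluded.

Now consider $J\pi J'\pi'$ with $J=(i,g,j)$ and $J'=(i',g',j')$. We get an equation
\[
\tau_1\dotsm\tau_m\,g'\,\tau'_1\dotsm\tau'_{m'}=g^{-1}
\]
in turns, and it suffices to show that $m,m'\le1$. By Lemma~\ref{lem:diverge}, if one of $m,m'$ is zero then both are. Assume that neither is. Let $v,v'\in\{v_a,v_b\}$ be the vertices corresponding to the colors of $\tau_m,\tau'_1$, and let $\hat v,\hat v'$ be the vertices of the opposite colors.

Moving $g'$ to the right by conjugation, Lemma~\ref{lem:diverge} shows that $g'v'\sim v$. Put $g''=\tau_mg'\tau'_1$. Then $g''g'^{-1}$ fixes the class of $v$, and by the same lemma it cannot diverge. Pass to a subsequence on which $g''$ is constant. We have $g''v'\sim v$ and
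\[
\tau_1\dotsm\tau_{m-1}\,g''\,\tau'_2\dotsm\tau'_{m'}=g^{-1}.
\]
Unless $m=m'=1$, the lemma now gives $m,m'\ge2$ and $g''\hat v'\sim\hat v$. So $g''$ permutes the classes of $v_a$ and $v_b$, whence $g''=1$ and $v=v'$. Then $g'=\tau_m^{-1}(\tau'_1)^{-1}$ is a fixed power of $a^n$ or $b^n$ for infinitely many $n$. Hence $g'=1$, and the turn $\tau'_1$ is the reverse of $\tau_m$. This gives $i'=j'$, so $J'$ is not a jump.
\end{proof}

\subsection{Attaching arcs}\label{sub:arcs}

For the rest of this section, suppose that $\gamma_1,\gamma_2$ do not freely generate a free group of rank two, so that $l_0<\infty$. Put
\[
l=\min(l_0,\ l_1/0.6,\ l_2/0.2),\qquad\omega=\lceil0.4\,l\rceil.
\]
Define the \emph{length} of a relation by giving each jump length $\omega$. The least length $L_0$ of a nondegenerate relation satisfies $l\le L_0\le l+2$. Thus $L_0\to\infty$ and $\omega/L_0\to0.4$.

Choose a nondegenerate relation of length $L_0$. Form $\Theta$ from $\Theta_0$ by attaching, for each jump in this relation, an \emph{arc} of $\omega$ edges with the same endpoints and the same total label. There is one exception. If the relation has two jumps, and these (possibly after reversing one) also occur together in a degenerate relation, we attach only the first arc. Every vertex of $\Theta$ has degree at most $8$.

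\begin{lemma}\label{lem:isolate}
The girth $L$ of $\wT$ satisfies $L_0\le L\le L_0+4$, and a closed reduced path of length $L$ runs over arcs at most twice. Moreover:
\begin{enumerate}
\item[\textup{(a)}] The two edges in a lift of any jump are at distance at least $\omega$ in $\wT$. For all but at most $C$ jumps, the distance exceeds $0.59L$.
\item[\textup{(b)}] Given edges $f,f'$ of $\wT$, at most $C$ lifts of jumps have their first edge within $L/25$ of $f$ and their second edge within $L/25$ of $f'$.
\end{enumerate}
\end{lemma}

\begin{proof}
The chosen relation gives a homotopically nontrivial closed path in $\Theta$ with label $1$. In the exceptional case we first replace the second jump by the first arc and at most four edges of $\Theta_0$. The result is still homotopically nontrivial, since by Lemma~\ref{lem:relations} one of the two paths between the jumps is long. So $L\le L_0+4<3\omega$.

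A cyclically reduced closed path with label $1$ and length less than $L_0$ must then be a degenerate relation $J\pi J'\pi'$. By construction, $J$ and $J'$ are the same arc. Reduced paths of length at most two in $\Theta_0$ are determined by their endpoints. If $J'$ is the reverse of $J$, then $\pi,\pi'$ are trivial and the path is not reduced. If $J'=J$, then $\pi=\pi'$, so $[J\pi]^2=1$ and $[J\pi]=1$, contrary to Lemma~\ref{lem:relations}. Hence $L\ge L_0$.

(a) Suppose that the distance is at most $0.59L$. A geodesic between the origins of the two edges contains at most one arc. With the jump, it forms a relation of length at most $0.59L+1+\omega<L_0$. This relation is degenerate, so the geodesic is an arc with at most two further edges at either end. Up to translation, there are at most $C$ pairs of edges joined in this way.

(b) Given two such lifts, join the origins of corresponding edges by geodesics. These have length at most $2L/25+1<\omega$, so they lie in $\wT_0$. With the two jumps, they form a relation of length at most $2\omega+4L/25+2<L_0$. So both geodesics have length at most two. Once one lift is fixed, at most $C$ choices remain for the other.
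\end{proof}

Fix a cyclically reduced closed path $w$ in $\Theta$ with length $L$ and label $1$.

\subsection{Weights and shares}\label{sub:weights}

The wedge point and the endpoints of the arcs cut $\Theta_0$ into at most six \emph{segments}. A segment is \emph{long} if its length is at least $N/5$. Each petal contains a long segment, so the other segments form a forest. As $L-2\omega>4N$, the path $w$ runs over a long segment.

Mark one edge of each segment, with weight equal to the length of the segment. Mark one edge of each arc, with weight $\sqrt N$. We are now in the setting of Section~\ref{sec:shortest}, and we use its notation.

\begin{lemma}\label{lem:shares}
There is an absolute constant $\kappa_0>0$ such that, if $\kappa\le\kappa_0$, then $\sigma_e\le C\mu_e/N$ for every marked edge $e$. In particular, the arcs have total share at most $C\eta$.
\end{lemma}

\begin{proof}
For a directed edge $e$, put $c_e=\min\{Q_e(x):\partial_ex=1\}$, with $c_e=\infty$ if $V_e=0$. It suffices to prove that $c_e\ge N/C$ for marked $e$.

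Start from $e_0=e$ and a minimizer $x_0$. Inductively, choose $e_k\to e_{k+1}$ so that $x_{k+1}=M_{e_{k+1}e_k}x_k$ has the largest possible value of $|\partial_{e_{k+1}}x_{k+1}|$. Stop at the marked edge of a long segment, or after $2L$ steps. By \eqref{eq:conserve}, the value $|\partial_{e_k}x_k|$ is unchanged at vertices of degree two, and it falls by a factor of at most seven at other vertices. The path meets arcs at most $C$ times, and between arcs it runs in the forest. It therefore passes at most $C$ vertices of higher degree. Thus throughout the path
\[
|\partial_{e_k}x_k|\ge1/C,\qquad Q_{e_k}(x_k)\le\lambda^{2L}c_e\le2c_e.
\]
If the path stops on a long segment, it follows that $c_e\ge N/C$.

First let $e$ minimize $c_e$ among the directed edges of arcs, and call the minimum $c_*$. Suppose that $c_*<\infty$ and that the path does not stop on a long segment. Then $e_k$ lies on an arc for some $L\le k\le2L$. The path does not begin with any $\pi_i$, because $w$ runs over a long segment. Since $\dim V_e\le2$, Lemma~\ref{lem:stray} gives
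\[
c_*/C\le Q_{e_k}(x_k)\le4\kappa c_*.
\]
This is impossible for small $\kappa$, so $c_*\ge N/C$. From any other marked edge, the path either stops on a long segment or reaches an arc. In both cases $c_e\ge N/C$.
\end{proof}

Extend the map $\wT_0\to X$ equivariantly over the lifted arcs, sending each to a path of length at most $m_B$. Define $\iota\colon\cK\to\ell^2G$ by letting $\iota1_e$ be $\mu_e^{-1/2}$ times the image in $X$ of the lifted segment or arc containing $e$, oriented as $e$. Then $\iota\partial$ sends each cell to its image in $X$, which is a cycle. So the self-adjoint operator
\[
\Gamma=\iota^*p\,\iota
\]
vanishes on $\cZ$, and its range lies in $\cZ^\perp$.

Let $P_s$ be the coordinate projection of $\cK$ onto the marked edges of segments. Two edges of $\wT_0$ with relative position in $B$ either coincide or form a lift of a jump. Hence
\begin{equation}\label{eq:expand}
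P_s\iota^*p_B\,\iota P_s=\beta P_s+A,\qquad A=\sum_JA_J,
\end{equation}
where $A_J$ has a single orbit of possibly nonzero entries. For $J=(i,g,j)$, these entries join the marked edges $e,e'$ of the lifted segments containing the two edges of a lift of $J$. Their modulus is $|p(1,g)|(\mu_e\mu_{e'})^{-1/2}$.

\begin{lemma}\label{lem:gram}
There is an operator $\Gamma'$ with $\norm{\Gamma'}\le C$ and $\norm{\Gamma-\Gamma'}_2\le C\eta$. Moreover, $\norm{\Gamma-\beta P_s-A}_2\le C\eta$.
\end{lemma}

\begin{proof}
On the orbit of a segment of length $\mu$, the operator $\iota$ is, up to a unitary, right convolution by
\[
\mu^{-1/2}(\pm1\pm\tau_1\pm\tau_1\tau_2\pm\dots\pm\tau_1\dotsm\tau_{\mu-1}),
\]
where the $\tau_k$ are the turns along the segment. This is a fixed expression in $a^n$ and $b^n$. Evaluate it first in the free group on these two letters. Turns of the same color are distinct, so the elements $\tau_1\tau_2,\tau_3\tau_4,\dots$ freely generate a subgroup, and their partial products form another basis of it. The same holds for $\tau_2\tau_3,\tau_4\tau_5,\dots$. Haagerup's inequality \cite{Ha} states that $\norm{\sum c_kt_k}\le2(\sum|c_k|^2)^{1/2}$ in the regular representation, for free generators $t_k$. Applying it separately to the terms with an even and an odd number of turns bounds the norm by $5$.

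In $G$ the norm is at most $\sqrt N$. By Lemma~\ref{lem:diverge}, each $*$--moment agrees for large $n$ with its value in the free group. So the spectral measure of the absolute value gives the interval $(6,\infty)$ a mass tending to zero. Truncating in the polar decomposition, we can write $\iota P_s=\iota'+\iota''$, where $\norm{\iota'}\le C$, $\norm{\iota''}\le C\sqrt N$, and $\norm{\iota''}_2\to0$ as $n\to\infty$. On the arcs, $\norm{\iota(1-P_s)}\le2m_BN^{-1/4}\le2\eta$.

Take $\Gamma'=\iota'^*p\,\iota'$. The first assertion follows from these bounds. The second follows from \eqref{eq:expand} and the estimate $\norm{\iota'^*(p-p_B)\iota'}_2\le C\eta$, since $p_B$ is bounded and independent of $n$.
\end{proof}

\section{Existence of free subgroups}\label{sec:free}

It remains to combine the local formulas with the estimates of Section~\ref{sec:construct}. In view of Lemma~\ref{lem:p}, the following statement implies Theorem~\ref{thm:main}.

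\begin{theorem}\label{thm:precise}
Let $G=\langle a,b\rangle$ be torsion-free, with $a,b\ne1$. Suppose that the finite cycles of the coset graph do not span a dense subspace of $\ell^2G$. Then for every sufficiently large even $N$, and all $n$ sufficiently large in terms of $N$, the elements $\gamma_1,\gamma_2$ of \eqref{eq:gamma} freely generate a free group of rank two.
\end{theorem}

\begin{proof}
We will choose $\kappa\le\min(\kappa_0,1/100)$, and then $\eta$, in terms of $\beta$ alone. Take $B$ as in Section~\ref{sec:construct}, and let $N\ge6$ be any even integer satisfying \eqref{eq:N}. Suppose that the conclusion fails for arbitrarily large $n$. Take such an $n$ for which the results of Section~\ref{sec:construct} hold, $1/L\le\eta$, and $L\ge1000N$. We derive two inequalities between $\theta$ and $\sigma$, one from $\cZ$ and one from $\cZ^\perp$.

Let $T',R,D,\Lambda$ be as in Proposition~\ref{prop:local}. The block of $R^*AR$ between two edges $f,f'$ is a sum over lifts of jumps. A lift can contribute only if its edges lie within $L/30+N\le L/25$ of $f$ and $f'$ respectively. By Lemma~\ref{lem:isolate}(b), each block has at most $C$ nonzero terms. Apply the Cauchy--Schwarz inequality in each block and sum, using the bound on the rows of $R$. With $e,e'$ as in \eqref{eq:expand}, we get
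\begin{equation}\label{eq:RAR}
\norm{R^*AR}_2^2\le C\sum_{J=(i,g,j)}|p(1,g)|^2\,\frac{\sigma_e\sigma_{e'}}{\mu_e\mu_{e'}}\le C\beta\sigma^2.
\end{equation}
The last step holds because a given pair of segments contains $\mu_e\mu_{e'}$ pairs $(i,j)$. For a single jump, the same estimate and Lemma~\ref{lem:shares} give $\norm{R^*A_JR}_2\le C/N$.

The operator $RT'R^*$ has propagation at most $L/2+L/15<0.59L-2N$. By Lemma~\ref{lem:isolate}(a), the trace $\Tr(T'R^*A_JR)=\Tr(RT'R^*A_J)$ vanishes for all but $C$ jumps. Hence $|\Tr(T'R^*AR)|\le C/N\le C\eta$. By Proposition~\ref{prop:local}(a) and \eqref{eq:RAR},
\[
|\Tr(D^*AD)|=|\Tr(P_\cX R^*AR)|\le C\sigma\sqrt{\beta\theta}+C\eta.
\]
Now $\Gamma D=0$, and $\norm{DD^*}_2\le1$ because $\dim\cX=1$. So Lemma~\ref{lem:gram} gives
\[
\beta\norm{P_sD}_2^2\le|\Tr(D^*AD)|+C\eta.
\]
By the bound on the rows of $R$ and Lemma~\ref{lem:shares}, we also have $\norm{(1-P_s)D}_2^2\le C\eta$. Since $\theta\le2\norm D_2^2+2/L$, we conclude that $\beta\theta\le C\sigma\sqrt{\beta\theta}+C\eta$, and therefore
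\begin{equation}\label{eq:first}
\beta\theta\le C(\sigma^2+\eta).
\end{equation}

Next we estimate $\Tr(\Lambda\Gamma)$ in two ways. Since $\Gamma=P_{\cZ^\perp}\Gamma$, Proposition~\ref{prop:local}(c) and the first part of Lemma~\ref{lem:gram} give
\[
|\Tr(\Lambda\Gamma)|\le C\sqrt{\sigma\theta}+C\eta.
\]
On the other hand, $\Tr(\Lambda A)=0$ by Lemma~\ref{lem:isolate}(a), because $\Lambda$ has propagation at most $L/30<\omega-2N$. Also $\Tr(\Lambda P_s)$ is the total share of the segments, which is at least $\sigma-C\eta$. By the second part of Lemma~\ref{lem:gram}, $|\Tr(\Lambda\Gamma)|\ge\beta\sigma-C\eta$. Thus
\begin{equation}\label{eq:second}
\beta\sigma\le C\sqrt{\sigma\theta}+C\eta.
\end{equation}

Recall that $\kappa^2\le C\theta$ and $\sigma\le2\kappa$. If $\eta$ is small enough in terms of $\beta$ and $\kappa$, then \eqref{eq:first} gives $\sigma^2\ge\beta\kappa^2/C$. With this lower bound, a further smallness condition on $\eta$ allows us to absorb the terms involving $\eta$ in both \eqref{eq:first} and \eqref{eq:second}. We obtain $\beta\theta\le C\sigma^2$ and $\beta^2\sigma\le C\theta$. As $\sigma>0$, these imply
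\[
\beta^3\le C\sigma\le2C\kappa.
\]
The constant is absolute, so choosing $\kappa$ to be a small enough multiple of $\beta^3$ gives a contradiction.
\end{proof}

\end{document}
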